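\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\hyp}{\mathbb H}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\hat}{\widehat}
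\renewcommand{\epsilon}{\varepsilon}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}

\title{The Birman exact sequence does not split measurably or tracially}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that in genus $g\ge 3$, a point on a Riemann surface cannot be chosen continuously even at random: the Birman exact sequence does not split over any probability-preserving action of a finite-index subgroup of the mapping class group. We prove this for trace-preserving actions on arbitrary semifinite von Neumann algebras, and for every subgroup that contains a power of each nonseparating Dehn twist. As consequences, the regular representation of a surface group does not extend to a unitary representation of any finite-index subgroup of its automorphism group, and the outer action of the mapping class group on the surface group factor does not virtually lift to an action. The bound on the genus is sharp.
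\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma=\Sigma_g$ be a closed oriented surface of genus $g\ge2$, and write $\pi=\pi_1(\Sigma,*)$. Forgetting the marked point gives the \emph{Birman exact sequence}
\begin{equation}\label{eq:BES}
1\to\pi\to\Mod(\Sigma_{g,*})\to\Mod(\Sigma_g)\to1,
\end{equation}
whose middle term has index two in $\Aut(\pi)$. For a subgroup $\Gamma\le\Mod(\Sigma_g)$, let $\tilde\Gamma\le \Mod(\Sigma_{g,*})$ denote its preimage. A splitting of $\tilde\Gamma\to\Gamma$ is the group-theoretic form of a continuous choice of a point on each Riemann surface in the corresponding cover of moduli space. Chen and Salter \cite{CS}, repairing an argument of Mess \cite{Mess}, proved that for $g\ge4$ there is no splitting when $\Gamma$ has finite index.

Passing to a finite-index subgroup is one of several ways to relax the splitting problem. A virtual splitting amounts to an action of $\tilde\Gamma$ on a nonempty set on which $\pi$ acts freely with finitely many orbits. One can replace this set by a measure space on which $\pi$ has a fundamental domain of finite measure. Such an action would arise from a \emph{random} choice of a point on each Riemann surface, and also from a realization of $\Gamma$ by area-preserving homeomorphisms. One can instead replace the set by a Hilbert space on which $\pi$ acts by finitely many copies of its regular representation. The following definition covers all of these cases. The notion of fundamental domain that it uses is taken from Ishan, Peterson and Ruth \cite{IPR}.

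\begin{definition}
Let $\M\neq0$ be a von Neumann algebra with a normal faithful semifinite trace $\Tr$, and let $\tilde\Gamma$ act on $\M$ by trace-preserving automorphisms. A \emph{fundamental domain} is a projection $p\in\M$ such that $\sum_{\gamma\in\pi}\gamma(p)=1$. The action is a \emph{tracial splitting} of \eqref{eq:BES} over $\Gamma$ if it has a fundamental domain of finite trace.
\end{definition}

In genus $2$ the Weierstrass points give a virtual splitting, and hence a tracial one. Our main result is that in higher genus none of these relaxations helps.

\begin{maintheorem}\label{thm:main}
Let $g\ge3$, and let $\Gamma\le\Mod(\Sigma_g)$ contain a nonzero power of the Dehn twist about each nonseparating curve. Then the Birman exact sequence has no tracial splitting over $\Gamma$.
\end{maintheorem}

The hypothesis holds for every subgroup of finite index, and for the subgroup generated by the $n$-th powers of all Dehn twists, for any $n\geq 1$. When $\M$ is commutative, Theorem \ref{thm:main} has the following consequences.

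\begin{maintheorem}\label{thm:measure}
Let $g$ and $\Gamma$ be as in Theorem \ref{thm:main}.
\begin{enumerate}
\item There is no probability-preserving action of $\Gamma$ on a space $\Omega$ that admits a measurable cocycle $\sigma:\Gamma\times\Omega\to\Mod(\Sigma_{g,*})$ with $\sigma(h,\omega)$ a lift of $h$.
\item There is no $\Gamma$-invariant Borel probability measure on the space of continuous sections of the universal curve over Teichm\"uller space.
\item No realization of $\Gamma$ by homeomorphisms of $\Sigma_g$ preserves a Borel probability measure.
\end{enumerate}
\end{maintheorem}

Nothing is assumed about the integrability of $\sigma$. The finitely supported case of (2) rules out multisections over finite covers of moduli space, including in genus $3$.

The noncommutative case gives obstructions of another kind. Write $L\pi$ for the group von Neumann algebra of $\pi$, a $\mathrm{II}_1$ factor. The action of $\Aut(\pi)$ on $L\pi$ induces a homomorphism $\Mod(\Sigma_g)\to\Out(L\pi)$.

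\begin{maintheorem}\label{thm:unitary}
Let $g$ and $\Gamma$ be as in Theorem \ref{thm:main}.
\begin{enumerate}
\item No nonzero projective unitary representation of $\tilde\Gamma$ restricts on $\pi$ to a subrepresentation of a finite multiple of the regular representation, twisted by any $2$-cocycle.
\item The homomorphism $\Gamma\to\Out(L\pi)$ does not lift to $\Aut(L\pi)$. The same holds with $L\pi\,\bar\otimes\,Q$ in place of $L\pi$, for any $\mathrm{II}_1$ factor $Q$ with the trivial action.
\end{enumerate}
\end{maintheorem}

For example, a discrete series representation of $\PSL_2(\R)$ has finite von Neumann dimension over a Fuchsian copy of $\pi$ \cite[Section 3.3]{GHJ}. By (1), its restriction to $\pi$ never extends unitarily to $\tilde\Gamma$.

We comment on earlier work. In genus $3$, Luo and Watanabe \cite{LW} proved that \eqref{eq:BES} does not split over finite-index subgroups containing the Johnson kernel. Markovic \cite{Mar} and Markovic--\v Sari\'c \cite{MS} proved that the full mapping class group is not realized by homeomorphisms, and Chen--Markovic \cite{CM} proved that the Torelli group is not realized by area-preserving homeomorphisms. A cocycle as in Theorem \ref{thm:measure}(1) would be a measurable embedding of $\Mod(\Sigma_g)$ in $\Mod(\Sigma_{g,*})$. It lies outside the scope of Kida's rigidity theorem \cite{Kida}, which concerns measure equivalences, and of Gurieva's theorem \cite{Gur}, which concerns embeddings of a mapping class group in itself. The lifting problem in Theorem \ref{thm:unitary}(2) is of the type introduced by Connes and Jones \cite{CJ} and studied by Popa \cite{Popa}. We stress that the Torelli group does not satisfy the hypothesis of Theorem \ref{thm:main}, so we do not recover the results about the Torelli group in \cite{CS,CM}.

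The argument of Mess, Chen and Salter ends with a computation in the second cohomology of a surface group. This step is unavailable to us: surface groups have free treeable actions, and every extension splits over such an action. We argue instead by recurrence. Think of a tracial splitting as a fictitious marked point. We first locate this point relative to every nonseparating curve. The main tool is an adaptation of the method of Adams \cite{Adams} and Ozawa \cite{Oz} for handling a nonamenable commutant, and it replaces the canonical reduction systems of \cite{CS,Kida}. The outcome is a projection $E(R)$, ``the point lies in $R$'', for each subsurface $R$ of genus one cut off by a bounding pair. We then push the handle of $R$ around a loop that crosses $R$. This sweeps $R$ monotonically along an infinite cyclic cover, and a recurrent point cannot be overtaken by a monotone sweep. It follows that $E(R)$ does not depend on $R$, which is impossible.

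Section \ref{sec:prelim} contains the facts about surfaces and traces that we need. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}, and Theorems \ref{thm:measure} and \ref{thm:unitary} are deduced from it in Section \ref{sec:cor}.

\section{Mapping class groups and traces}\label{sec:prelim}

Throughout, $g\ge3$ and $\Gamma$ is as in Theorem \ref{thm:main}. Our general reference for mapping class groups is \cite{FM}.

\subsection{Lines, regions, and arcs}

Fix a hyperbolic metric on $\Sigma$, with universal cover $\hyp$. In this paper a \emph{curve} is a \emph{nonseparating} simple closed geodesic, and a \emph{multicurve} is a union of disjoint curves. The \emph{lines} of a multicurve $M$ are the components of its preimage in $\hyp$, and its \emph{regions} are the components of the complement of that preimage. Lines and regions together are called \emph{cells}; they partition $\hyp$. The regions and lines are the vertices and edges of a tree. For a single curve $a$, we write $V_a$ for the set of regions and $d$ for the tree metric on $V_a$. The group $\pi$ is transitive on $V_a$.

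A \emph{half-plane} of $M$ is an open half-plane $L$ bounded by a line of $M$, and $L^*$ is the opposite half-plane. The \emph{outer half-planes} of a region $v$ are those that are disjoint from $v$ and bounded by a boundary line of $v$.

The group $\Mod(\Sigma_{g,*})$ acts on the circle at infinity, and so carries cells and half-planes of a multicurve to those of its image. We refer to the preimages of a mapping class in $\Mod(\Sigma_{g,*})$ as its \emph{lifts}. For $v\in V_a$, let $\theta_v$ be the lift of the twist $T_a$ that is the identity on $v$ away from thin collars of the boundary lines. It fixes every geodesic in the closure of $v$, and it is the only lift of $T_a$ that fixes two distinct boundary lines of $v$. Hence it commutes with the stabilizer of $v$ in $\Mod(\Sigma_{g,*})$. If $v$ and $w$ are adjacent along a line $\ell$, then $\theta_v\theta_w^{-1}$ generates the stabilizer of $\ell$ in $\pi$.

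An \emph{arc} of $M$ is a $\pi$-orbit of unordered pairs of distinct lines that bound a common region. Equivalently, it is a homotopy class of essential arcs, not necessarily simple, in a component of $\Sigma\setminus M$. A class that is pseudo-Anosov on a component has no periodic arc in that component.

\begin{lemma}\label{lem:thurston}
Let $M$ be a multicurve with at most two components, and let $S$ be a component of $\Sigma\setminus M$. Then $\Gamma$ contains a free group of rank two that is supported on $S$ and acts freely on the arcs in $S$.
\end{lemma}

\begin{proof}
Since $g\ge3$, the surface $S$ has positive genus, so it is filled by two curves $d_1,d_2$ that are nonseparating in $\Sigma$. Choose $n\ge3$ with $T_{d_1}^n,T_{d_2}^n\in\Gamma$. By Thurston's construction \cite[Section 14.1]{FM}, these generate a free group in which every element not conjugate to a power of a generator is pseudo-Anosov on $S$. Take a subgroup of rank two in its commutator subgroup.
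\end{proof}

Let $\Gamma_a$ be the stabilizer of $a$ in $\Gamma$, and $\tilde\Gamma_a$ its preimage in $\tilde\Gamma$. For curves $a,b$, the \emph{type} of a pair $(v,w)\in V_a\times V_b$ is its $\pi$-orbit. The group $\Gamma_a\cap\Gamma_b$ acts on the set of types.

\begin{lemma}\label{lem:orbits}\ 
\begin{enumerate}
\item Let $a,b$ be equal or disjoint curves. If $v\in V_a$ and $w\in V_b$ have disjoint closures, then the type of $(v,w)$ has infinite orbit under $\Gamma_a\cap\Gamma_b$.
\item If $v,w\in V_a$ and $d(v,w)\ge3$, then no nonzero power of $T_a$ fixes the type of $(v,w)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), at least two lines of $a\cup b$ separate $v$ from $w$. The two nearest to $v$ form an arc, which depends equivariantly on the type. Apply Lemma \ref{lem:thurston}.

In (2), suppose that a lift of $T_a^n$ fixes $v$ and $w$. It then fixes the path $v,v_1,v_2,\dots,w$ between them. It fixes two boundary lines of $v_1$ and two of $v_2$, so it equals both $\theta_{v_1}^n$ and $\theta_{v_2}^n$. This forces $n=0$.
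\end{proof}

\subsection{Blocks and handle-pushing}

A \emph{block} is a compact subsurface of $\Sigma$ of genus one with two boundary components and connected complement. We identify isotopic blocks, and usually take the boundary to be geodesic. The boundary is a bounding pair, and $\Mod(\Sigma_g)$ is transitive on blocks.

\begin{definition}
Let $A\subset\Sigma$ be a one-holed torus. Collapsing $A$ to a point $x$ gives a closed surface $\Sigma/A$. Let $\alpha,\beta$ be simple loops in $\Sigma/A$ that cross transversely at $x$ and meet nowhere else. The preimages in $\Sigma$ of thin annular neighborhoods of $\alpha$ and $\beta$ are blocks $R$ and $R'$. Two blocks obtained in this way are said to \emph{cross}.
\end{definition}

Suppose that $R$ and $R'$ cross, with $\partial R=a_0\cup a_1$ and $\partial R'=c_0\cup c_1$. Let $\hat\Sigma\to\Sigma$ be the infinite cyclic cover defined by intersection number with $a_0$. Represent $f=T_{c_0}T_{c_1}^{-1}$ by a homeomorphism supported in $R'$. Since $f$ acts trivially on homology, its lifts to $\hat\Sigma$ commute with the deck group. Let $\hat f$ be the one that is the identity over $\Sigma\setminus R'$.

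\begin{lemma}\label{lem:push}
After possibly exchanging $c_0$ and $c_1$, the following holds. If $\hat R\subset\hat\Sigma$ is any lift of $R$, with boundary $\hat a_0\cup\hat a_1$, then $\hat f(\hat a_0)$ is isotopic to $\hat a_1$.
\end{lemma}

\begin{proof}
Work in $\Sigma/A$, where $f$ pushes $x$ once around $\beta$. Choose coordinates $(s,r)\in\R/\Z\times[-1,1]$ on the annulus around $\beta$ in which $x=(0,0)$, and in which $a_0$ and $a_1$ appear as the segments $s=-\epsilon$ and $s=\epsilon$. Number the $c_i$ so that the push is in the direction of increasing $s$. Then $x$ first meets $a_0$ at $s=1-\epsilon$, and drags it a distance $\epsilon$. So $f(a_0)$ is isotopic, by an isotopy supported in the annulus and fixing $x$, to $a_0$ with a short finger passing around $x$. Sliding the rest of the curve across the thin neighborhood of $\alpha$ turns it into $a_1$. Outside $R'$, this isotopy moves $a_0$ to $a_1$ through $R$. Its lift therefore carries $\hat f(\hat a_0)$ to $\hat a_1$.
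\end{proof}

The next lemma is proved by Putman's method \cite{Put}.

\begin{lemma}\label{lem:connected}
Any two blocks are joined by a finite sequence of blocks in which consecutive terms cross.
\end{lemma}

\begin{proof}
Crossing generates a $\Mod(\Sigma_g)$-invariant equivalence relation on blocks. By transitivity, it is enough to show that the class of one block is preserved by a generating set. The Humphries generators \cite[Section 4.4]{FM} are the twists about a chain $e_1,\dots,e_{2g}$ and about one boundary component of a regular neighborhood $R$ of $e_1\cup e_2\cup e_3$. This $R$ is a block, and every generator except $T_{e_4}$ preserves it.

Let $A\subset R$ be a neighborhood of $e_1\cup e_2$. The curve $e_4$ misses $A$ and meets the annulus $R/A$ in a single arc joining its two sides. Sliding this arc onto $x$ gives a loop $\beta$, and hence a block $R'$ that crosses $R$ and has $e_4$ as a boundary component. Thus $T_{e_4}$ preserves $R'$, and so preserves the class of $R$.
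\end{proof}

\subsection{Equivariant families}\label{sec:families}

Consider a tracial splitting $\M$ with a fundamental domain $p$, and scale the trace so that $\Tr(p)=1$. Write $\|m\|_2^2=\Tr(m^*m)$. A family $m=(m_z)_{z\in Z}$ in $\M$, indexed by a countable $\pi$-set, is \emph{equivariant} if $\gamma(m_z)=m_{\gamma z}$ for all $\gamma\in\pi$.

\begin{lemma}\label{lem:transport}
For any equivariant family $m$ and any fundamental domains $q,q'$,
\[
\sum_z\|m_zq\|_2^2=\sum_z\|q'm_z\|_2^2.
\]
If moreover $m_z\ge0$ and $\sum_z m_z\le1$, then $\Tr(m_z)\le1$ for every $z$ with trivial stabilizer.
\end{lemma}

\begin{proof}
By invariance of the trace,
\[
\sum_z\|m_zq\|_2^2=\sum_{z,\gamma}\|\gamma(q')m_zq\|_2^2=\sum_{z,\gamma}\|q'm_{\gamma^{-1}z}\gamma^{-1}(q)\|_2^2=\sum_z\|q'm_z\|_2^2.
\]
For the second statement, $\Tr(m_z)=\sum_\gamma\Tr(\gamma(p)m_z)=\sum_\gamma\Tr(pm_{\gamma^{-1}z})\le\Tr(p)$.
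\end{proof}

We write $\|m\|^2$ for the common value of these sums. It does not depend on the fundamental domain, so it is unchanged when $m$ is transported by an element of $\tilde\Gamma$. It is also unchanged by taking adjoints, and it does not increase under left or right multiplication by an equivariant family of contractions. It vanishes only for $m=0$. If a uniformly bounded sequence of families tends to zero in this norm, then each entry tends to zero $\sigma$-weakly. Taking $Z$ to be a point and $m=1$ shows that every fundamental domain has trace $1$.

\begin{definition}
A \emph{distribution} for a curve $a$ is an equivariant family $y=(y_v)_{v\in V_a}$ of positive elements with $\sum_vy_v=1$. For a set $W$ of regions, or for a half-plane $W$, we write $y(W)$ for the sum of $y_v$ over the regions in $W$.
\end{definition}

When $\M=L^\infty(X)$, a distribution assigns to each point of $X$ a probability measure on the regions of $a$. The group $\Gamma_a$ acts on distributions by $(hy)_v=\tilde h(y_{\tilde h^{-1}v})$, where $\tilde h$ is any lift of $h$. We call $y$ \emph{invariant} if it is fixed by $\Gamma_a$.

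Distributions $y,y'$ for curves $a,b$ need not commute, but they have a joint law. For a type $O\subset V_a\times V_b$, put
\[
\mu_{y,y'}(O)=\big\|\big(y_v^{1/2}\,{y'_w}^{1/2}\big)_{(v,w)\in O}\big\|^2 .
\]
This is a probability measure on types. It is symmetric in $y$ and $y'$, and $\mu_{hy,hy'}=h_*\mu_{y,y'}$ for $h\in\Gamma_a\cap\Gamma_b$. An invariant probability measure gives no mass to an infinite orbit, so Lemma \ref{lem:orbits} implies the following.

\begin{lemma}\label{lem:orth}\ 
\begin{enumerate}
\item Let $y,y'$ be invariant distributions for equal or disjoint curves. Then $y_vy'_w=0$ whenever $v$ and $w$ have disjoint closures.
\item Let $y,y'$ be distributions for $a$, both fixed by $T_a^k\in\Gamma$ with $k\ne0$. Then $y_vy'_w=0$ whenever $d(v,w)\ge3$.
\end{enumerate}
\end{lemma}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\para{Setting up} Assume for a contradiction that $\M$ is a tracial splitting over $\Gamma$, and keep the notation of Section \ref{sec:families}.

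\subsection{Invariant distributions}

\begin{proposition}\label{prop:exist}
Every curve has an invariant distribution.
\end{proposition}

Fix a curve $a$, write $V=V_a$, and choose $o\in V$. Let $B_r\subset V$ be the ball of radius $r$ about $o$. A fundamental domain $q$ determines a distribution
\[
x^q_v=\sum_{\gamma o=v}\gamma(q).
\]
If $\tilde h\in\tilde\Gamma_a$ is a lift of $h$ that fixes $o$, then $hx^q=x^{\tilde h(q)}$. We regard a function on types as a $\pi$-invariant function $\varphi$ on $V\times V$. Since $q\le x^q_o$, computing the joint law with the fundamental domain $q$ gives
\begin{equation}\label{eq:law}
\int\varphi\,d\mu_{y,x^q}=\sum_v\varphi(v,o)\Tr(qy_v).
\end{equation}
Call a set of distributions \emph{tight} if $\Tr(p\,y(V\setminus B_r))\to0$ as $r\to\infty$, uniformly over the set. We need two lemmas. The first lets us take limits, although the tree is not locally finite.

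\begin{lemma}\label{lem:limit}
Let $(y^m)$ be a tight sequence of distributions. Along any free ultrafilter, there is a distribution $y$ such that $y^m(L)\to y(L)$ $\sigma$-weakly for every half-plane $L$. A distribution is determined by its values on half-planes.
\end{lemma}

\begin{proof}
Let $Q_L$ be the limit of $y^m(L)$. Then $Q_L+Q_{L^*}=1$, and the sum of the $Q_L$ over any set of disjoint half-planes is at most $1$. Define $y_v=1-\sum Q_L\ge0$, the sum being over the outer half-planes of $v$. The same formula recovers any distribution from its values on half-planes.

The set $V\setminus B_r$ is the set of regions in a disjoint union of half-planes, one for each edge leaving $B_r$. Let $W_r$ be the sum of the $Q_L$ over these. By telescoping, $\sum_{v\in B_r}y_v=1-W_r$, and by tightness $\Tr(pW_r)\to0$. So the positive $\pi$-invariant element $1-\sum_vy_v$ annihilates $p$, and hence is zero. Thus $y$ is a distribution. Telescoping inside a half-plane gives $y(L)\le Q_L$. Adding the same inequality for $L^*$ shows that equality holds.
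\end{proof}

The second lemma says that slowly varying functions do not notice a change of fundamental domain.

\begin{lemma}\label{lem:slow}
Let $p'$ be a fundamental domain and let $\eta>0$. There is a constant $D$ with the following property. If $\varphi:V\times V\to[-1,1]$ is $\pi$-invariant and $\epsilon$-Lipschitz in its first variable, then for every fundamental domain $q$,
\[
\Big|\int\varphi\,d\mu_{x^p,x^q}-\int\varphi\,d\mu_{x^{p'},x^q}\Big|\le D\epsilon+\eta.
\]
\end{lemma}

\begin{proof}
Put $X=\sum_\gamma\varphi(\gamma o,o)\gamma(p)$ and $X'=\sum_\gamma\varphi(\gamma o,o)\gamma(p')$. These are contractions, and by \eqref{eq:law} the difference to be estimated is $\Tr(q(X-X'))$. For $\delta\in\pi$, let $J_\delta=\sum_\gamma\gamma(p\,\delta(p'))$. The summands have orthogonal left supports and orthogonal right supports. So $J_\delta$ is a $\pi$-invariant contraction, and
\[
XJ_\delta-J_\delta X'=\sum_\gamma\big(\varphi(\gamma o,o)-\varphi(\gamma\delta o,o)\big)\,\gamma(p\,\delta(p'))
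\]
has operator norm at most $\epsilon\,d(o,\delta o)$.

For a finite set $F\subset\pi$, let $J=1-\sum_{\delta\in F}J_\delta$. Then $pJ=p\,(1-\sum_{\delta\in F}\delta(p'))$, so we may choose $F$ with $\|pJ\|_2\le\eta/2$. Since $J$ is $\pi$-invariant, Lemma \ref{lem:transport} gives $\|Jq\|_2=\|qJ\|_2\le\eta/2$. By Cauchy--Schwarz, $|\Tr(q(XJ-JX'))|\le\eta$. The lemma follows with $D=\sum_{\delta\in F}d(o,\delta o)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:exist}]
Choose $k>0$ with $t=T_a^k\in\Gamma$. This element is central in $\Gamma_a$. Write $x=x^p$. There are three steps.

\begin{claim}[\bf Step 1]
The set $\{t^nx:n\in\Z\}$ is tight.
\end{claim}

\begin{proof}
Let $\mu_n=\mu_{t^nx,x}$. By \eqref{eq:law}, we must show that $\mu_n(d\ge N)\to0$ as $N\to\infty$, uniformly in $n$. Let $\A$ be the set of arcs of $a$. By Lemma \ref{lem:thurston}, there are $h_1,h_2\in\Gamma_a$ generating a free group that acts freely on $\A$. This group is nonamenable, so there is a constant $\kappa$ such that
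\begin{equation}\label{eq:gap}
\|\nu\|_1\le\kappa\big(\|h_1\nu-\nu\|_1+\|h_2\nu-\nu\|_1\big)\qquad\text{for all }0\le \nu\in\ell^1(\A).
\end{equation}

Each interior vertex of the path from $v$ to $w$ determines an arc. For $N\ge2$, let $\rho(v,w)\in\ell^1(\A)$ be the sum of the point masses at these arcs, divided by $\max(N,d(v,w))$. The map $\rho$ depends only on the type and is $\Gamma_a$-equivariant. It is $(2/N)$-Lipschitz in each variable, its values have norm at most $1$, and $\|\rho(v,w)\|_1\ge1/2$ when $d(v,w)\ge N$. Put $\nu_n=\int\rho\,d\mu_n$.

Since $h_i$ commutes with $t$, we have $h_i\nu_n=\int\rho\,d\mu_{t^nh_ix,\,h_ix}$. Write $h_ix=x^{p_i}$, fix $\eta>0$, and let $D$ serve in Lemma \ref{lem:slow} for both $p_1$ and $p_2$. Pair $\rho$ with an arbitrary function $\A\to[-1,1]$, and make the two replacements
\[
\mu_{t^nh_ix,\,h_ix}\ \rightsquigarrow\ \mu_{t^nh_ix,\,x}\ \rightsquigarrow\ \mu_{t^nx,\,x}.
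\]
Each changes the integral by at most $2D/N+\eta$. For the first, this is Lemma \ref{lem:slow} with the variables exchanged. For the second, translate by $t^{-n}$, which preserves Lipschitz constants, and then apply the lemma. Hence $\|h_i\nu_n-\nu_n\|_1\le4D/N+2\eta$. By \eqref{eq:gap},
\[
\mu_n(d\ge N)\le2\|\nu_n\|_1\le 4\kappa\,(4D/N+2\eta).
\]
The constant $D$ depends on $\eta$ but not on $n$ or $N$, so the claim follows.
\end{proof}

Apply Lemma \ref{lem:limit} to the averages $\frac1m\sum_{n=1}^mt^nx$. This gives a distribution $y$ fixed by $t$. Let $\mathcal C$ be the set of all distributions fixed by $t$. It is convex and $\Gamma_a$-invariant. For $y',y''\in\mathcal C$, let $\|y'-y''\|$ denote the norm of the equivariant family $(y'(L)-y''(L))_L$, indexed by the half-planes of $a$.

\begin{claim}[\bf Step 2]
The set $\mathcal C$ is tight, and it is bounded for this distance.
\end{claim}

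\begin{proof}
Let $y'\in\mathcal C$. By Lemma \ref{lem:orth}(2), the positive contractions $y(B_r)$ and $y'(V\setminus B_{r+2})$ have product zero. Therefore $y'(V\setminus B_{r+2})\le y(V\setminus B_r)$, which proves tightness.

Next, $y(L)-y'(L)=y(L)y'(L^*)-y(L^*)y'(L)$. Using the two expressions for the norm in Lemma \ref{lem:transport} in turn,
\begin{align*}
\big\|\big(y(L)y'(L^*)\big)_L\big\|^2&\le\big\|\big(y(L)^{1/2}y'(L^*)^{1/2}\big)_L\big\|^2
=\big\|\big(y_v^{1/2}y'(L^*)^{1/2}\big)_{v\subset L}\big\|^2\\
&=\big\|\big(y_v^{1/2}{y'_w}^{1/2}\big)_{v\subset L,\ w\subset L^*}\big\|^2 .
\end{align*}
The last family is indexed by triples $(L,v,w)$, and each pair $(v,w)$ occurs $d(v,w)$ times. Its squared norm is thus the mean of $d$ under $\mu_{y,y'}$, which is at most $2$. The other term is bounded in the same way.
\end{proof}

\begin{claim}[\bf Step 3]
Some distribution is fixed by $\Gamma_a$.
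\end{claim}

\begin{proof}
The map $y'\mapsto((y'(L)-y(L))p)_L$ embeds $\mathcal C$ isometrically as a bounded convex subset of a Hilbert space. The group $\Gamma_a$ acts on $\mathcal C$ by isometries. The action extends to the closure, and it fixes the circumcenter of the closure. Choose $y^m\in\mathcal C$ converging to this point, so that $\|hy^m-y^m\|\to0$ for all $h\in\Gamma_a$. The limit provided by Lemma \ref{lem:limit} is fixed by $\Gamma_a$.
\end{proof}

This completes the proof of the proposition.
\end{proof}

\subsection{The projections $E$}

For a half-plane $L$ of a curve $a$, define the projection
\[
P_L=\bigvee_y\supp y(L),
\]
where $y$ ranges over all invariant distributions for $a$. It should be read as ``the point lies in the closure $\overline L$''. The definition involves no choices, so $\phi(P_L)=P_{\phi L}$ for all $\phi\in\tilde\Gamma$. For half-planes of the same curve, $L\subset L'$ implies $P_L\le P_{L'}$. By Proposition \ref{prop:exist} an invariant $y$ exists, and so
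\begin{equation}\label{eq:cover}
1-P_L\le 1-y(L)=y(L^*)\le P_{L^*}.
\end{equation}
By Lemma \ref{lem:orth}(1), if $L,L'$ are half-planes of a common multicurve, then
\begin{equation}\label{eq:disjoint}
\overline L\cap\overline{L'}=\emptyset\quad\Longrightarrow\quad P_LP_{L'}=0.
\end{equation}
It follows that the projections attached to the half-planes of one multicurve all commute. Indeed, $P_L$ commutes with $P_{L^*}$ by \eqref{eq:cover}. For $L,L'$ as in \eqref{eq:disjoint}, each of $P_L$ and $1-P_{L^*}$ is orthogonal to each of $P_{L'}$ and $1-P_{L'^*}$.

For a line $\ell=\partial L$ and a region $v$ of a curve $a$, put
\[
E(\ell)=P_LP_{L^*},\qquad E(v)=1-\sum_{K\text{ an outer half-plane of }v}P_K.
\]
These are projections, by \eqref{eq:cover} and \eqref{eq:disjoint}. A cell of a multicurve is the intersection of one cell of each component, and we define its projection to be the product of theirs.

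\begin{lemma}\label{lem:pvm}
For each multicurve, the projections $E(\tau)$ of its cells $\tau$ are pairwise orthogonal and sum to $1$. They satisfy $\phi(E(\tau))=E(\phi\tau)$ for $\phi\in\tilde\Gamma$. If one multicurve contains another, then the projection of a cell of the smaller is the sum of the projections of the cells of the larger that it contains.
\end{lemma}

\begin{proof}
Equivariance is clear. Consider first a single curve. If a cell $\tau$ lies in a half-plane $L$, then $E(\tau)P_{L^*}=0$. For a region this holds because $L^*$ lies in one of its outer half-planes, and for a line it follows from \eqref{eq:disjoint}. Together with \eqref{eq:cover} and the definition of $E(\partial L)$, this gives
\begin{equation}\label{eq:inside}
\tau\subset\overline L\quad\Longrightarrow\quad E(\tau)\le P_L.
\end{equation}
Given two distinct cells, there is an $L$ such that one lies in $L$ and the other in $\overline{L^*}$. So their projections are orthogonal.

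Let $y$ be an invariant distribution and let $v$ be a region. By \eqref{eq:cover} we have $P_K=E(\partial K)+(1-P_{K^*})$, and so
\[
1=E(v)+\sum_KE(\partial K)+\sum_K(1-P_{K^*}),
\]
the sums being over the outer half-planes of $v$. The last sum annihilates $y_v$, since $v\subset K^*$. Thus $\supp y_v\le\sum_\tau E(\tau)$ for every $v$, and $\sum_\tau E(\tau)=1$.

Now let $\tau,\tau'$ be disjoint cells of two disjoint curves. There are half-planes $L,L'$ of these curves with $\tau\subset\overline L$, $\tau'\subset\overline{L'}$ and $\overline L\cap\overline{L'}=\emptyset$. By \eqref{eq:disjoint} and \eqref{eq:inside}, $E(\tau)E(\tau')=0$. On the other hand, cells of the components of a multicurve that meet pairwise have a common point, by Helly's theorem in the dual tree. The remaining assertions follow by multiplying together the partitions of $1$ that belong to the components.
\end{proof}

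If $Y\subset\hyp$ is a union of cells of a multicurve, we write $E(Y)$ for the sum of their projections. By Lemma \ref{lem:pvm}, enlarging the multicurve does not change it. For a subset of $\Sigma$, or of a cover of $\Sigma$, we apply $E$ to its preimage in $\hyp$.

\subsection{Recurrence of Dehn twists}

The next proposition says that a point which does not lie on $a$ is recurrent under twisting about $a$. The idea is that a nonrecurrent point must wind around a boundary line of its region, and then it can be moved across that line invariantly.

\begin{proposition}\label{prop:rec}
Let $T_a^k\in\Gamma$ with $k\ne0$, and let $v\in V_a$. Then $E(v)$ is a supremum of projections of finite trace that are fixed by $\theta_v^k$.
\end{proposition}

\begin{proof}
Let $\mathcal N$ be the fixed algebra of $\theta_v^k$ in $E(v)\M E(v)$. Let $z_v$ be $E(v)$ minus the supremum of the projections of finite trace in $\mathcal N$. Then $z_v$ is central in $\mathcal N$, and it annihilates every positive element of $\mathcal N$ of finite trace. The stabilizer $G$ of $v$ in $\tilde\Gamma_a$ commutes with $\theta_v$, so it preserves $\mathcal N$ and $z_v$. We must show that $z_v=0$.

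Choose curves $d_1,d_2$ that fill $\Sigma\setminus a$. Let $u$ and $w$ range over the cells of $a\cup d_1$ and of $a\cup d_2$, respectively, that lie in $v$. These cells are fixed by $\theta_v$. So the positive elements $E(u)E(w)E(u)$ lie in $\mathcal N$, and their sum is $E(v)$. If the pair $(u,w)$ has trivial stabilizer in $\pi$, then the corresponding element has finite trace by Lemma \ref{lem:transport}, and $z_v$ annihilates it.

Suppose instead that some $\gamma\ne1$ in $\pi$ preserves $u$ and $w$. Its axis lies in the closures of both, so it crosses no line of $a$, $d_1$ or $d_2$. As $d_1$ and $d_2$ fill, the axis is a boundary line $\ell$ of $v$, and $(u,w)$ is the pair $(u_\ell,w_\ell)$ of regions adjacent to $\ell$. Different lines give different pairs, since the stabilizers of two boundary lines generate a group containing elements with other axes. Therefore the elements
\[
b_\ell=z_vE(u_\ell)E(w_\ell)E(u_\ell)\in\mathcal N,\qquad\ell\subset\partial v,
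\]
are positive and sum to $z_v$.

For $\phi\in G$, put $b'_\ell=\phi(b_{\phi^{-1}\ell})$. This is another family of positive elements of $\mathcal N$ with sum $z_v$. Both families are equivariant under the stabilizer of $v$ in $\pi$. Translating the elements $b_\ell^{1/2}b'_{\ell'}b_\ell^{1/2}$ by $\pi$ to the other regions gives an equivariant family with sum at most $1$. A pair of distinct lines has trivial stabilizer. So for $\ell\ne\ell'$, Lemma \ref{lem:transport} shows that $b_\ell^{1/2}b'_{\ell'}b_\ell^{1/2}$ has finite trace. It lies in $z_v\mathcal N$, so it is zero, and $b_\ell b'_{\ell'}=0$. Consequently
\[
b_\ell=b_\ell z_v=b_\ell b'_\ell=z_vb'_\ell=b'_\ell .
\]
The family $(b_\ell)$ is thus $G$-equivariant. It extends to a $\tilde\Gamma_a$-equivariant family $(b_{v_1,v_2})$ indexed by ordered pairs of adjacent regions, with $\sum_{v_2}b_{v_1,v_2}=z_{v_1}$.

Let $y$ be an invariant distribution for $a$. For each region $v_1$ we have $z_{v_1}\le E(v_1)\le y_{v_1}$, since $y(K)\le P_K$ for each outer half-plane $K$. Hence
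\[
y'_{v_1}=y_{v_1}-z_{v_1}+\sum_{v_2}b_{v_2,v_1}
\]
defines another invariant distribution. If $K$ is the outer half-plane of $v$ bounded by $\ell$, then $b_\ell\le y'(K)\le P_K$. But also $b_\ell\le E(v)\le1-P_K$. So $b_\ell=0$ for all $\ell$, and $z_v=0$.
\end{proof}

We need the same statement for two twists at once. Let $c_0,c_1$ be disjoint curves, and choose $k\neq0$ with $T_{c_0}^k,T_{c_1}^k\in\Gamma$. Let $u=v_0\cap v_1$ be a region of $c_0\cup c_1$, with $v_i\in V_{c_i}$, and put $\vartheta_i=\theta_{v_i}^k$.

\begin{lemma}\label{lem:two}
The projection $E(u)$ is the supremum of the left supports of the vectors in $L^2(E(u)\M E(u))$ that are fixed by both $\vartheta_0$ and $\vartheta_1$.
\end{lemma}

\begin{proof}
Both $\vartheta_i$ fix all the boundary lines of $u$. So they preserve $E(u)$, and their commutator, which lies in $\pi$, is trivial. Let $r$ be $E(u)$ minus the supremum in question. It is fixed by both $\vartheta_i$. Suppose that $r\ne0$. By Proposition \ref{prop:rec}, there is a $\vartheta_1$-fixed projection $q_1$ of finite trace such that $\xi_1=rq_1r\ne0$. By the same proposition, there is a $\vartheta_0$-fixed projection $q_0$ of finite trace such that $\xi_0=rq_0r$ satisfies $\Tr(\xi_0\xi_1)>0$. Project $\xi_0$ orthogonally to the $\vartheta_1$-fixed subspace of $L^2(r\M r)$. The result is nonzero, and it is fixed by both $\vartheta_i$. This contradicts the definition of $r$.
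\end{proof}

\subsection{Sweeping a block}

Recall that a block $R$ includes its boundary, so that $E(R)=E(\operatorname{int}R)+E(\partial R)$.

\begin{proposition}\label{prop:sweep}
If the blocks $R$ and $R'$ cross, then $E(R)=E(R')$.
\end{proposition}

\begin{proof}
By symmetry, it is enough to show that $E(R)$ is orthogonal to $E(\Sigma\setminus R')$. We use the notation of Lemma \ref{lem:push}. Let $\hat R$ be a lift of $R$ to $\hat\Sigma$, and let $u$ be a region of $c_0\cup c_1$ lying over $\Sigma\setminus R'$. We will show that $E(\hat R)E(u)=0$. Summing over $\hat R$ and $u$ then gives the result.

For $n\ge0$, let $a_n$ and $\hat a_n$ be the geodesics isotopic to $f^n(a_0)$ and $\hat f^n(\hat a_0)$. By Lemma \ref{lem:push}, this agrees with the earlier notation for $n=1$. Consecutive curves $a_n,a_{n+1}$ are disjoint, and $\hat a_n$ separates the two ends of $\hat\Sigma$. Let $Y_0$ be the closed side of $\hat a_0$ that contains $\hat R$, and let $Y_n$ be the closed side of $\hat a_n$ that contains the same end. Then $\hat R=Y_0\setminus\operatorname{int}Y_1$. Since $\hat f$ preserves the ends, $Y_{n+1}\subset\operatorname{int}Y_n$ for all $n$. Applying Lemma \ref{lem:pvm} to the multicurves $a_n\cup a_{n+1}$, one at a time, gives
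\begin{equation}\label{eq:chain}
E(Y_0)\ge E(Y_1)\ge E(\operatorname{int}Y_1)\ge E(Y_2)\ge E(Y_3)\ge\cdots.
\end{equation}

Choose $k\ge2$ with $T_{c_0}^k,T_{c_1}^k\in\Gamma$, and let $\phi=\vartheta_0\vartheta_1^{-1}\in\tilde\Gamma$, with $\vartheta_i$ as in Lemma \ref{lem:two}. This is the lift of $f^k$ that is the identity on $u$, so it covers $\hat f^k$. Hence $\phi(E(Y_0))=E(Y_k)$. If $\xi\in L^2(\M)$ is fixed by $\phi$, then
\[
\|E(Y_k)\xi\|_2=\|\phi(E(Y_0)\xi)\|_2=\|E(Y_0)\xi\|_2 .
\]
By \eqref{eq:chain}, it follows that $(E(Y_0)-E(Y_k))\xi=0$. Lemma \ref{lem:two} now gives $(E(Y_0)-E(Y_k))E(u)=0$. Finally, \eqref{eq:chain} also gives
\[
E(\hat R)=E(Y_0)-E(\operatorname{int}Y_1)\le E(Y_0)-E(Y_k),
\]
so $E(\hat R)E(u)=0$.
\end{proof}

\para{The contradiction} By Proposition \ref{prop:sweep} and Lemma \ref{lem:connected}, the projection $E(R)$ is the same for all blocks $R$. Any block $R$ belongs to a decomposition of $\Sigma$ into $g-1\ge2$ blocks with disjoint interiors, arranged in a cycle. These blocks cover $\Sigma$, so the common value of $E$ is $1$. The interior of $R$ is disjoint from the other blocks of the decomposition, so $E(\operatorname{int}R)=0$.

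Every curve $b$ lies in the interior of some block, and therefore $E(b)=0$. Applying this to the two boundary curves of $R$, we obtain
\[
1=E(R)=E(\operatorname{int}R)+E(\partial R)=0.
\]
This contradicts $\M\ne0$, and proves Theorem \ref{thm:main}. \qed

\section{Proofs of Theorems \ref{thm:measure} and \ref{thm:unitary}}\label{sec:cor}

In each case we show that the object in question would give a tracial splitting over $\Gamma$.

\begin{proof}[Proof of Theorem \ref{thm:measure}]
It is enough to produce a measure-preserving action of $\tilde\Gamma$ on a space $X$ on which $\pi$ has a fundamental domain of measure $1$, and to take $\M=L^\infty(X)$.

For (1), let $X=\Omega\times\pi$. An element $\phi\in\tilde\Gamma$ with image $h\in\Gamma$ acts by
\[
\phi\cdot(\omega,\gamma)=\big(h\omega,\ \phi\,\gamma\,\sigma(h,\omega)^{-1}\big).
\]
The cocycle identity shows that this is an action. It preserves the product of the given measure with counting measure, and $\Omega\times\{1\}$ is a fundamental domain.

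For (2), the universal cover of the universal curve is a bundle of disks over Teichm\"uller space, on which $\tilde\Gamma$ acts. Let $X$ be its space of continuous sections, with the compact-open topology. Evaluation at one point of Teichm\"uller space shows that $\pi$ acts freely on $X$ with a Borel fundamental domain. Teichm\"uller space is simply connected, so $X/\pi$ is the space of continuous sections of the universal curve. Lift the invariant measure to $X$.

For (3), let $X=\hyp$ with the lifted measure. The lifts to $\hyp$ of the homeomorphisms in the realization form a group, and its conjugation action on $\pi$ identifies it with $\tilde\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unitary}]
For (1), let $U$ be such a representation on a Hilbert space $\mathcal H$, and let $c$ be the $2$-cocycle on $\pi$. Let $\mathcal R$ be the hyperfinite $\mathrm{II}_1$ factor, and let $\tilde\Gamma$ act on $\M=B(\mathcal H)\,\bar\otimes\,\mathcal R$ by $\Ad U\otimes\mathrm{id}$. Nontrivial conjugacy classes in $\pi$ are infinite, so the twisted group algebra $L_c\pi$ is a $\mathrm{II}_1$ factor. By hypothesis, $\mathcal H\otimes L^2(\mathcal R)$ has finite dimension $s>0$ over $L_c\pi\,\bar\otimes\,\mathcal R^{\mathrm{op}}$. Modules over a $\mathrm{II}_1$ factor are classified by their dimension. So this module is isomorphic to $\ell^2(\pi)\otimes\mathcal K$, where $\mathcal K$ is a right $\mathcal R$-module of dimension $s$. The projection onto $\delta_1\otimes\mathcal K$ commutes with $\mathcal R^{\mathrm{op}}$, and hence lies in $\M$. It is a fundamental domain of trace $s$.

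For (2), let $Q$ be $\C$ or a $\mathrm{II}_1$ factor, let $N=L\pi\,\bar\otimes\,Q$, and suppose that $\beta:\Gamma\to\Aut(N)$ is a lift. For $\phi\in\tilde\Gamma$ with image $h$, the automorphism of $N$ induced by $\phi$ equals $\Ad(u_\phi)\circ\beta_h$ for a unitary $u_\phi\in N$ that is unique up to a scalar. The formula
\[
U_\phi\,\xi=u_\phi\,\beta_h(\xi)=\phi(\xi)\,u_\phi
\]
defines a projective unitary representation of $\tilde\Gamma$ on $L^2(N)$, in which $\pi$ acts by left multiplication. Since $\phi$ fixes $Q$ pointwise, $U_\phi$ lies in the commutant $\M=B(\ell^2\pi)\,\bar\otimes\,Q^{\mathrm{op}}$ of the left action of $Q$. So $\Ad U$ is a trace-preserving action on $\M$, and the projection onto $\delta_1\otimes L^2(Q)$ is a fundamental domain of trace $1$.
\end{proof}

\end{document}
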